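\documentclass[12pt]{article}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Gpd}{\mathsf{G}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Random graphs, outlying eigenvalues,\\ and the ghost ideal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the ghost ideal in the uniform Roe algebra of a random sequence of regular graphs: almost surely, it is generated by the Kazhdan projection. As a consequence we compute exactly how the Baum--Connes conjecture fails for the associated coarse groupoid. The assembly map is an isomorphism in odd degree, and in even degree it is injective with cokernel $\ell^\infty(\N,\Z)/\bigoplus_\N\Z$. The same computation applies to a Gromov monster group with commutative coefficients.

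The main ingredient is a version of Friedman's second eigenvalue theorem in which weights are chosen after the graph. With high probability, \emph{every} bounded self-adjoint weighting of a random regular graph has only boundedly many eigenvalues outside a given neighbourhood of the spectrum of its universal cover.
\end{abstract}

\section{Introduction}

Let $X$ be a bounded geometry metric space. Its \emph{uniform Roe algebra} $C^*_u(X)$ is the norm closure of the finite propagation operators on $\ell^2(X)$. This is the reduced $C^*$-algebra of the coarse groupoid $\Gpd(X)$ \cite{STY,Roe}, so there is a Baum--Connes assembly map
\begin{equation}\label{assmap}
\mu:K_*^{top}(\Gpd(X))\to K_*(C^*_u(X)).
\end{equation}
Taking coefficients in $\ell^\infty(X,\mathcal K)$ gives the usual coarse assembly map instead.

Higson, Lafforgue and Skandalis \cite{HLS} used expanders to show that such maps need not be isomorphisms. Their argument rests on the following operators.

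\begin{definition}\label{ghostdef}
Let $G_n=(V_n,E_n)$ be finite connected graphs of uniformly bounded degree with $|V_n|\to\infty$. Let $X=\bigsqcup V_n$, with the edge metric on each $V_n$ and infinite distance between different $V_n$. An operator $a\in C^*_u(X)$ is a \emph{ghost} if
$$
\max_{x,y\in V_n}|a_{xy}|\to0\quad\text{as }n\to\infty .
$$
The ghosts form a closed ideal $I(X)$. The \emph{Kazhdan projection} $p$ is the orthogonal projection of $\ell^2(X)$ onto the functions that are constant on each $V_n$.
\end{definition}

For an expander, $p$ is a non-compact element of $I(X)$, and in many cases its $K$-theory class is known to lie outside the image of assembly \cite{HLS,WY,Willett}. This is only a lower bound on the failure of the conjecture. To compute the failure one needs control over \emph{all} ghosts. Other kinds of failure do occur: surjectivity of coarse assembly can fail in odd degree \cite{KSV}, and projections of Kazhdan type can destroy injectivity \cite{OpenAI}. All ghosts are compact precisely when $X$ has property A \cite{RW}. Beyond that case there are results on ranks of ghosts and on the ideals they generate \cite{Wang,LZZ,GQW}, but we know of no expander whose ghost ideal had been determined.

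In this paper we determine the ghost ideal, and the cokernel of \eqref{assmap}, for generic sequences of graphs. We use Willett's model \cite{Willett}.

\begin{definition}\label{model}
Fix $d\geq3$. Let $(a_n)$ be integers greater than $d$, with $da_n$ even, such that $\sum a_n^{-1+r}<\infty$ for some $r>0$. A \emph{random sequence of graphs} is obtained by choosing each $G_n$ independently and uniformly among the simple $d$-regular graphs on $\{1,\dots,a_n\}$.\footnote{Almost surely only finitely many $G_n$ are disconnected. We replace those by their components.}
\end{definition}

Willett proved that the coarse assembly map of such a sequence is almost surely injective but not surjective. The next two theorems show that, in the uniform Roe algebra, the Kazhdan projection accounts for the whole of the failure.

\begin{theorem}\label{ghostthe}
Let $X$ be the space associated to a random sequence of graphs. Almost surely,
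$$
I(X)=\overline{\operatorname{span}}\,\{upw~|~u,w\in\ell^\infty(X)\}.
$$
In particular, the ghost ideal is generated by $p$, and is Morita equivalent to $\ell^\infty(\N)$.
\end{theorem}

\begin{theorem}\label{kthe}
Almost surely, the following hold for the assembly map \eqref{assmap}.
\begin{enumerate}
\item It is an isomorphism in odd degree.
\item In even degree there is an exact sequence
$$
0\to K_0^{top}(\Gpd(X))\xrightarrow{\ \mu\ }K_0(C^*_u(X))\to \ell^\infty(\N,\Z)\Big/\bigoplus_\N\Z\to0 .
$$
For $S\subseteq\N$, the part of $p$ over $\bigsqcup_{n\in S}V_n$ maps to the class of the characteristic function of $S$.
\end{enumerate}
\end{theorem}

The same computation applies to the classical kind of counterexample to the Baum--Connes conjecture with coefficients, in which a group contains an expander.

\begin{corollary}\label{monster}
There are a finitely generated group $\Gamma$ and an invariant ideal $\mathcal A\subseteq\ell^\infty(\Gamma)$ such that the assembly map $K_*^{top}(\Gamma;\mathcal A)\to K_*(\mathcal A\rtimes_r\Gamma)$ is an isomorphism in odd degree, and is injective with cokernel $\ell^\infty(\N,\Z)/\bigoplus_\N\Z$ in even degree.
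\end{corollary}

These results come from a theorem about a single random graph, for which we need one more definition.

\begin{definition}\label{periodic}
Let $G=(V,E)$ be a finite connected $d$-regular graph, with universal cover $\pi:T\to G$. A \emph{periodic operator} of size $k$ is a bounded finite propagation operator $A$ on $\ell^2(T,\C^k)$ that commutes with the deck group. Its matrix also acts on deck invariant functions, and so defines an operator $A_G$ on $\ell^2(V,\C^k)$.
\end{definition}

A periodic operator of propagation one is just a choice of $k\times k$ matrix weights on the vertices and oriented edges of $G$. In that case $A_G$ is the weighted adjacency operator, and $A$ is its lift to the tree.

\begin{theorem}\label{specthe}
For all $d\geq 3$, $k,R\geq1$ and $\epsilon>0$ there are constants $m$ and $C$ such that a uniformly random $d$-regular graph $G$ on $n$ vertices has the following property with probability at least $1-C/n$.

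For every self-adjoint periodic operator $A$ of size $k$, propagation at most $R$ and norm at most one, at most $m$ eigenvalues of $A_G$, counted with multiplicity, lie at distance $\epsilon$ or more from the spectrum of $A$.
\end{theorem}

Weights that are signs or permutation matrices can be conjugated away on a tree. So we get the following special case.

\begin{corollary}
For all $d\geq3$, $k\geq1$ and $\epsilon>0$ there is $m$ such that the following holds with probability $1-O(1/n)$. Every signed adjacency matrix of $G$, and every $k$-sheeted cover of $G$, has at most $m$ eigenvalues of modulus greater than $2\sqrt{d-1}+\epsilon$.
\end{corollary}

For constant weights, Friedman's theorem \cite{Friedman} says that only the trivial eigenvalue is exceptional. Bordenave and Collins \cite{BC} extended this to any fixed matrix polynomial in random permutations; see also \cite{CGTV}. Those theorems fail with polynomially small probability, so a union bound cannot make them uniform over exponentially many weightings. That uniformity is essential here, as $C^*_u(X)$ contains all of $\ell^\infty(X)$. Nor can the exceptional directions be named in advance: every $\pm1$ vector is an eigenvector with eigenvalue $d$ for some signing. The local-to-global correlation argument of \cite{BRS} does apply to all signings, but it only controls eigenvalues above a threshold of order $d^{3/4}$.

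The key step in the proof is a determinant inequality, Proposition \ref{detthe}. For a positive definite matrix with unit diagonal indexed by a finite tree, the determinant is at most the product of the minors along the edges. We show that on a random regular graph this remains true, up to a small exponential error, for all well-conditioned matrices most of whose entries are small. The inequality is asymptotically sharp at the Green's function of the universal cover. Differentiating it there gives the positivity that limits the number of exceptional eigenvalues.

Several ideas are borrowed. First moment entropy inequalities on random regular graphs are due to Bowen \cite{Bowen}, and Backhausz and Szegedy \cite{BS} applied such inequalities to eigenvectors. The closest antecedent we know is Austin's work \cite{Austin}, which uses a determinantal entropy to prove strong convergence of random unitary representations of free groups. Bounding an extreme eigenvalue by comparing an integral with its expectation is also the strategy of \cite{GH}. The separate treatment of concentrated and spread out vectors goes back to Kahn and Szemer\'edi \cite{FKS}, and Lemma \ref{linear} is a form of the linearization trick \cite{HT}.

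Our constants depend on the size $k$. For this reason we do not determine the cokernel of assembly for the non-uniform Roe algebra; see Remark \ref{roerem}.

\subsection*{Outline of the paper}

Section \ref{treesec} contains deterministic facts about periodic operators. Section \ref{probsec} contains the probabilistic estimates, including the determinant inequality. In Section \ref{outsec} we combine these to prove Theorem \ref{specthe}. In Section \ref{mainsec} we deduce Theorems \ref{ghostthe} and \ref{kthe} and Corollary \ref{monster}.

\subsection*{Notation and conventions}

The degree $d\geq3$ is fixed, and all constants may depend on it. The notation $\lesssim$ hides a factor depending only on $d$. In Sections \ref{treesec} to \ref{outsec}, $G=(V,E)$ is a simple $d$-regular graph on $n$ vertices. A property holds \emph{with high probability} if it holds for uniformly random $G$ with probability at least $1-C/n$, where $C$ depends only on the parameters fixed beforehand. In proving such a statement we may assume that $n$ is large. We may also assume that $G$ is connected \cite[Lemma 4.3]{Willett}.

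We write $B(x;r)$ for a closed ball, and $N_r$ for the cardinality of a ball of radius $r$ in $T$. A vertex $x\in V$ is \emph{$r$-singular} if $\pi$ is not injective on $B(\tilde x;r)$, where $\tilde x$ is a lift of $x$. Such a vertex is within distance $r$ of a cycle of length at most $2r$. For a set $S$ of vertices, $E(S)$ is the set of edges inside $S$, and $\chi_S$ is the coordinate projection.

For an operator $K$ on $\ell^2(V,\C^k)$, we write $K_{xy}$ for its $k\times k$ blocks, $K_x=K_{xx}$, and $K_e$ for the $2k\times2k$ compression to the endpoints of an edge $e$. If $K$ is instead a deck invariant operator on $\ell^2(T,\C^k)$, then $K_x$ and $K_e$ are defined for $x\in V$ and $e\in E$ by choosing any lift. The trace $\tr$ and the Hilbert--Schmidt norm $\|\cdot\|_2$ are not normalized.

We have $(A_G)_{xy}=\sum_{\tilde y\in\pi^{-1}(y)}A_{\tilde x\tilde y}$. The map $A\mapsto A_G$ preserves products, adjoints and the identity, also for operators between spaces of different sizes. If $A$ has propagation at most $R$, then $\|A_G\|\leq N_R\|A\|$.

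\section{Some operator theory on trees}\label{treesec}

Our goal in this section is to express a positive operator of propagation one through its Green's function, and to reduce general periodic operators to that case.

\begin{definition}
Let $0<\epsilon<1$. A periodic operator $H$ is \emph{$\epsilon$-positive} if it has propagation at most one and $\epsilon\leq H\leq1$.

For a positive invertible operator $K$, either on $\ell^2(V,\C^k)$ or deck invariant on $\ell^2(T,\C^k)$, define
$$
\beta(K):=\sum_{e\in E}\log\det K_e-(d-1)\sum_{x\in V}\log\det K_x .
$$
\end{definition}

Note that $H_G$ need not be positive when $H$ is. The next lemma is a known form of the exactness of the Bethe approximation on trees; compare \cite{BBGSS}.

\begin{lemma}\label{bethe}
Let $H$ be $\epsilon$-positive and let $W=H^{-1}$. Then, extending blocks by zero,
\begin{equation}\label{local}
H_G=\sum_{e\in E}(W_e)^{-1}-(d-1)\sum_{x\in V}(W_x)^{-1}.
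\end{equation}
Moreover,
\begin{equation}\label{logdet}
\sum_{x\in V}\tr\,(\log W)_x=\beta(W).
\end{equation}
\end{lemma}

\begin{proof}
For adjacent $x,y\in T$, let $H^{x,y}$ be the compression of $H$ to the component of $T\setminus\{x\}$ containing $y$. It is invertible, as $H\geq\epsilon$. Put
$$
M_{xy}=H_{xy}\big((H^{x,y})^{-1}\big)_{yy}H_{yx}.
$$
The Schur complement formula gives $(W_x)^{-1}=H_{xx}-\sum_{z\sim x}M_{xz}$. For $e=\{x,y\}$, it shows that $(W_e)^{-1}$ has $(x,y)$ block $H_{xy}$ and $(x,x)$ block $H_{xx}-\sum_{z\sim x,\,z\neq y}M_{xz}$. On summing over the $d$ edges at $x$, each $M_{xz}$ occurs $d-1$ times. This proves \eqref{local}.

The formula $\tau(K)=\sum_{x\in V}\tr K_x$ defines a trace on the bounded deck invariant operators. For $s\in[0,1]$ let $H(s)=1-s+sH$, which is $\epsilon$-positive, and let $W(s)=H(s)^{-1}$. Using \eqref{local} block by block,
\begin{align*}
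\frac{d}{ds}\beta(W(s))&=\sum_e\tr\big((W(s)_e)^{-1}W'(s)_e\big)-(d-1)\sum_x\tr\big((W(s)_x)^{-1}W'(s)_x\big)\\
&=\tau\big(H(s)W'(s)\big)=\frac{d}{ds}\tau(\log W(s)).
\end{align*}
Both $\beta(W(s))$ and $\tau(\log W(s))$ vanish at $s=0$, so \eqref{logdet} follows.
\end{proof}

As a first consequence, $H_G$ is almost positive on sets that contain few edges.

\begin{lemma}\label{sparsepos}
Let $H$ be $\epsilon$-positive and let $\delta>0$. Let $v\in\ell^2(V,\C^k)$, and suppose that $|E(S)|\leq(1+\delta)|S|$ for every subset $S$ of the support of $v$. Then $\langle H_Gv,v\rangle\geq-\delta\|v\|^2$.
\end{lemma}

\begin{proof}
Let $W=H^{-1}$ and $f(x)=\langle(W_x)^{-1}v(x),v(x)\rangle$. As $W\geq1$, we have $0\leq f(x)\leq\|v(x)\|^2$. For a positive definite matrix $M$,
$$
\langle M^{-1}v,v\rangle=\sup_w\big(2\operatorname{Re}\langle v,w\rangle-\langle Mw,w\rangle\big).
$$
Take $M=W_e$ with $e=\{x,y\}$, and restrict $w$ to be supported at one endpoint. This gives $\langle(W_e)^{-1}v,v\rangle\geq\max\{f(x),f(y)\}$. Put $S_t=\{x~|~f(x)>t\}$. By \eqref{local} and regularity,
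\begin{align*}
\langle H_Gv,v\rangle&\geq\sum_xf(x)-\sum_{\{x,y\}\in E}\min\{f(x),f(y)\}\\
&=\int_0^\infty\big(|S_t|-|E(S_t)|\big)\,dt\ \geq\ -\delta\sum_xf(x)\ \geq\ -\delta\|v\|^2.\qedhere
\end{align*}
\end{proof}

Next, we reduce the propagation to one at the cost of increasing the size.

\begin{lemma}\label{linear}
For all $k,R\geq1$ and $\epsilon>0$ there are $k'$ and $\epsilon'>0$, independent of $G$, with the following property. Let $A$ be periodic of size $k$ and propagation at most $R$, with $0\leq A\leq1$. Then there are an $\epsilon'$-positive operator $H$ of size $k'$ and an isometry $J_G:\ell^2(V,\C^k)\to\ell^2(V,\C^{k'})$ of propagation at most $R$ such that
$$
\langle A_Gv,v\rangle\leq-3\epsilon\|v\|^2\quad\Longrightarrow\quad\langle H_GJ_Gv,J_Gv\rangle\leq-\epsilon'\|v\|^2 .
$$
\end{lemma}

\begin{proof}
Let $N=N_R$, $k'=kN$, and $Y=\{(x,y)\in T\times T~|~d(x,y)\leq R\}$. The deck group acts freely, so the balls $B(x;R)$ can be enumerated equivariantly. This identifies $\ell^2(Y,\C^k)$ with $\ell^2(T,\C^{k'})$, with the pair $(x,y)$ lying over $x$. The formula $(Jv)(x,y)=N^{-1/2}v(y)$ defines a periodic isometry of propagation at most $R$.

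Let $\Delta$ be the Laplacian of the graph on $Y$ that joins $(x,y)$ to $(x',y)$ when $x\sim x'$. It is periodic of propagation one. Each component of this graph is a copy of the ball of radius $R$. Hence $\Delta J=0$ and $c(1-JJ^*)\leq\Delta\leq2d$ for some $c=c(R)>0$.

Let $A'$ be the operator of propagation zero whose entry between $(x,y)$ and $(x,z)$ is
$$
\frac{N}{|B(y;R)\cap B(z;R)|}\,A_{yz}.
$$
It is self-adjoint and periodic, $\|A'\|\leq N^2$, and $J^*A'J=A$. Set $M=(N^2+N^4/\epsilon)/c$ and $H'=A'+M\Delta+2\epsilon$. If $u=Jv+w$ with $J^*w=0$, then positivity of $A$ gives
$$
\langle H'u,u\rangle\geq2\epsilon\|u\|^2-2N^2\|v\|\|w\|+\frac{N^4}{\epsilon}\|w\|^2\geq\epsilon\|u\|^2 .
$$
Also $H'\leq b:=N^2+2dM+2\epsilon$. So $H=H'/b$ is $\epsilon'$-positive for $\epsilon'=\epsilon/b$. The identities $J^*J=1$ and $J^*HJ=(A+2\epsilon)/b$ descend to $G$, and the lemma follows.
\end{proof}

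The last lemma of this section is the familiar norm localization property of trees.

\begin{lemma}\label{onl}
If $A$ is a bounded operator on $\ell^2(T)$ of propagation at most an integer $R\geq1$, then $\|A\|\leq2\sup_{z\in T}\|A\chi_{B(z;3R)}\|$.
\end{lemma}

\begin{proof}
Fix a root. For each $i\geq0$, partition the vertices at levels in $[2Ri,2R(i+1))$ according to their ancestor at level $\max\{0,2Ri-R\}$. Each piece lies in a ball of radius $3R$. Distinct pieces whose indices $i$ have the same parity are more than $2R$ apart, so $A$ sends vectors supported on them to orthogonal vectors. Treating the two parities separately gives the bound.
\end{proof}

\section{Some probabilistic estimates}\label{probsec}

The main result of this section is Proposition \ref{detthe}. We use the configuration model, in which $d$ half-edges are attached to each vertex and all $dn$ half-edges are paired uniformly at random. Each simple graph arises from $(d!)^n$ pairings. The probability of obtaining a simple graph is bounded below by a positive constant depending only on $d$ \cite{Bollobas}.

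We begin with two standard facts.

\begin{lemma}\label{sparse}
Let $\delta>0$ and $r\geq1$.
\begin{enumerate}
\item There is $\eta>0$ such that, with high probability, $|E(S)|\leq(1+\delta)|S|$ whenever $|S|\leq\eta n$.
\item With high probability, at most $\delta n$ vertices are $r$-singular.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s\leq n/2$. There are at most $2^{ds}(ds)^u$ ways to choose $u$ disjoint pairs among the half-edges at a given set of $s$ vertices. Each choice occurs in the pairing with probability at most $(dn/2)^{-u}$. So the expected number of $s$-element sets containing at least $u$ edges is
\begin{equation}\label{count}
\lesssim\Big(\frac{3n}{s}\Big)^s2^{ds}\Big(\frac{2s}n\Big)^u=b^s\Big(\frac{2s}{n}\Big)^{u-s},\qquad\text{where } b:=3\cdot2^{d+1}.
\end{equation}
For part 1, choose $\eta<1/2$ with $b(2\eta)^\delta\leq1/2$, and take $u=s+\lfloor\delta s\rfloor+1$. For $s\leq\eta n$ the right hand side of \eqref{count} is at most $s2^{-s}/(\eta n)$. Summing over $s$ gives $O(1/n)$.

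For part 2, take $u=s\leq2r$. This shows that the expected number of $r$-singular vertices is bounded independently of $n$. Now apply Markov's inequality.
\end{proof}

The next lemma says that correlations along the edges of $G$ must be paid for in entropy. It is important that the constant $c_d$ does not depend on $\Omega$ or $F$. For a probability space $(\Omega,\gamma)$ and a probability measure $\nu$ on $\Omega^V$, write $\Ent(\nu)=\int\log(d\nu/d\gamma^V)\,d\nu$ for the relative entropy.

\begin{lemma}\label{entropy}
There is a constant $c_d$ with the following property. Fix a probability space $(\Omega,\gamma)$ and a bounded symmetric measurable function $F:\Omega^2\to\R$. With probability at least $1-\exp(-n)$, every probability measure $\nu$ on $\Omega^V$ of finite relative entropy satisfies
$$
\sum_{\{x,y\}\in E}\E_\nu F(\xi_x,\xi_y)\leq\Ent(\nu)+\frac{dn}2\log\Big(\frac1{n^2}\sum_{x,y\in V}\E_\nu\exp F(\xi_x,\xi_y)\Big)+c_dn .
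$$
\end{lemma}

\begin{proof}
Let $q=dn/2$. For $\xi\in\Omega^V$ put
$$
f(\xi)=\frac1{n^2}\sum_{x,y\in V}\exp F(\xi_x,\xi_y),\qquad \Phi_G(\xi)=\sum_{\{x,y\}\in E}F(\xi_x,\xi_y)-q\log f(\xi).
$$
Fix $\xi$. The numbers $\exp(F(\xi_x,\xi_y))/f(\xi)$, taken over two-element subsets of $V$, have sum at most $n^2/2$. So the sum of $\exp\Phi_G(\xi)$ over all graphs on $V$ with $q$ edges is at most $(n^2/2)^q/q!$. The number of simple $d$-regular graphs is $\gtrsim(2q-1)!!/(d!)^n\geq q!/(d!)^n$. Since $q!\geq(q/3)^q$, the average of $\exp\Phi_G(\xi)$ over these graphs is
$$
\lesssim(d!)^n\,\frac{(n^2/2)^q}{(q!)^2}\leq(d!)^n\Big(\frac{18}{d^2}\Big)^q.
$$
It is therefore at most $\exp((c_d-1)n)$ for a suitable $c_d$.

Integrate over $\xi$ and apply Markov's inequality. With probability at least $1-\exp(-n)$ we get $\log\int\exp\Phi_G\,d\gamma^V\leq c_dn$. For such $G$ and any $\nu$, Jensen's inequality gives
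$$
\E_\nu\Phi_G-\Ent(\nu)\leq\log\int\exp\Phi_G\,d\gamma^V\leq c_dn .
$$
It also gives $\E_\nu\log f\leq\log\E_\nu f$, which completes the proof.
\end{proof}

We apply this to many independent copies of a Gaussian field. The error $c_dn$ then becomes negligible.

\begin{proposition}\label{detthe}
For all $k\geq1$, $\Lambda>1$ and $\delta>0$ there is $\theta>0$ such that the following holds with high probability. Every operator $K$ on $\ell^2(V,\C^k)$ with
$$
K\geq\Lambda^{-1},\qquad K_x\leq\Lambda\ \text{ for all }x,\qquad\|K\|_2\leq\theta n
$$
satisfies $\log\det K\leq\beta(K)+\delta n$.
\end{proposition}

\begin{proof}
Multiplying $K$ on both sides by $\bigoplus_x(K_x)^{-1/2}$ does not change $\log\det K-\beta(K)$, and multiplies $\|K\|_2$ by at most $\Lambda$. So it suffices to treat operators with $K_x=1$ for all $x$ and $K\geq\Lambda^{-2}$. For these, $\beta(K)=\sum_e\log\det K_e$, and all off-diagonal blocks lie in the compact set
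$$
\mathcal C=\{C\in M_k(\C)~|~\|C\|\leq1-\Lambda^{-2}\}.
$$

We first choose the function $F$; it will not depend on $K$, $G$ or $n$. Gaussians are centred and complex, so covariance $\Sigma$ means density proportional to $\det(\Sigma)^{-1}\exp(-\langle\Sigma^{-1}z,z\rangle)$. For $C\in\mathcal C$ and $z,w\in\C^k$, put
$$
\Sigma_C=\begin{pmatrix}1&C\\C^*&1\end{pmatrix},\qquad \ell_C(z,w)=-\log\det\Sigma_C-\big\langle(\Sigma_C^{-1}-1)(z,w),(z,w)\big\rangle .
$$
Thus $\exp\ell_C$ is the density of the Gaussian of covariance $\Sigma_C$ with respect to the standard Gaussian. Write $\E_C$ for expectation under covariance $\Sigma_C$. Then $\E_C\,\ell_{C'}$ is continuous in $(C,C')$, and
$$
\E_C\,\ell_C=-\log\det\Sigma_C-\tr(1-\Sigma_C)=-\log\det\Sigma_C .
$$
Let $\delta'=\delta/2d$. By compactness there is a finite set $\mathcal N\subseteq\mathcal C$, containing $0$ and closed under adjoints, such that for each $C\in\mathcal C$ some $C'\in\mathcal N$ satisfies
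\begin{equation}\label{net}
\E_C\,\ell_{C'}\geq-\log\det\Sigma_C-\delta' .
\end{equation}
Choose $M>0$ with $\E_C\,\ell_{C'}^2\leq M\delta'$ for all $C,C'\in\mathcal C$. Then choose an integer $j$ with
\begin{equation}\label{jdef}
\frac d2\log(3|\mathcal N|)+c_d\leq\frac{j\delta}2 .
\end{equation}
Let $\Omega=(\C^k)^j$ with its standard Gaussian measure $\gamma$, and define
$$
F(z,w)=\min\Big\{Mj,\ \max_{C\in\mathcal N}\sum_{i=1}^j\ell_C(z_i,w_i)\Big\}.
$$
This function is symmetric, $0\leq F\leq Mj$, and $\int\exp F\,d\gamma^2\leq|\mathcal N|$.

Extend $\E_C$ to functions on $\Omega^2$ by taking the $j$ pairs $(z_i,w_i)$ to be independent. As $F$ is bounded, $\E_C\exp F$ is continuous in $C$. So there is $\theta_0\in(0,1)$ such that $\E_C\exp F\leq2|\mathcal N|$ whenever $\|C\|_2\leq\theta_0$. Set $\theta=\theta_0\exp(-Mj/2)$.

Now suppose that $G$ satisfies the conclusion of Lemma \ref{entropy} for $F$. Given a normalized $K$ with $\|K\|_2\leq\theta n$, let $\nu$ be the law on $\Omega^V$ of $j$ independent Gaussian vectors of covariance $K$. We estimate the three terms in that lemma.

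First, as $\tr K=kn$,
$$
\Ent(\nu)=j(\tr K-kn-\log\det K)=-j\log\det K .
$$

Second, let $e=\{x,y\}$ be an edge. Choose $C'$ as in \eqref{net} for $C=K_{xy}$, and let $Y=\sum_i\ell_{C'}(z_i,w_i)$. We have $F\geq\min\{Mj,Y\}\geq Y-Y^2/(Mj)$ and $\E_CY^2\leq j^2M\delta'$. Hence
$$
\E_\nu F(\xi_x,\xi_y)\geq j(-\log\det K_e-2\delta').
$$

Third, the proportion of pairs $(x,y)\in V^2$ with $\|K_{xy}\|_2>\theta_0$ is at most $\theta^2/\theta_0^2=\exp(-Mj)$. These pairs include the diagonal. Therefore
$$
\frac1{n^2}\sum_{x,y}\E_\nu\exp F(\xi_x,\xi_y)\leq2|\mathcal N|+1\leq3|\mathcal N| .
$$

Substituting in Lemma \ref{entropy}, dividing by $j$ and using \eqref{jdef}, we get
$$
-\beta(K)-d\delta'n\leq-\log\det K+\frac{\delta n}2 .
$$
As $d\delta'=\delta/2$, this is the required inequality.
\end{proof}

\section{Outlying eigenvalues of weighted graphs}\label{outsec}

Our goal in this section is to prove Theorem \ref{specthe}. We first record that functional calculus on $G$ and on $T$ agree at most places.

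\begin{lemma}\label{calculus}
Let $h$ be a continuous function on $[-d-1,d+1]$, and let $\delta>0$. With high probability, every self-adjoint periodic operator $H$ of propagation and norm at most one satisfies
$$
\sum_{x\in V}\|h(H_G)_x-h(H)_x\|+\sum_{e\in E}\|h(H_G)_e-h(H)_e\|\leq\delta n .
$$
\end{lemma}

\begin{proof}
Both $H$ and $H_G$ have spectrum in $[-d-1,d+1]$. By uniform approximation we may assume that $h$ is a polynomial, of degree at most $r\geq1$. Then $h(H_G)=h(H)_G$, and the summand at a vertex or edge vanishes unless it involves an $r$-singular vertex. Each summand is at most $2\sup|h|$. Apply part 2 of Lemma \ref{sparse}.
\end{proof}

The next proposition is the derivative of Proposition \ref{detthe} at the Green's function.

\begin{proposition}\label{flat}
For all $k\geq1$, $\epsilon\in(0,1)$ and $L\geq1$ there is $\theta>0$ such that the following holds with high probability. Let $H$ be $\epsilon$-positive of size $k$. Let $P$ be a positive operator on $\ell^2(V,\C^k)$ with $\|P_x\|\leq L$ for all $x$ and $\|P\|_2\leq\theta n$. Then
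$$
\tr(H_GP)>-\frac{\epsilon n}{2}.
$$
\end{proposition}

\begin{proof}
Let $\Lambda=d+1+\epsilon^{-1}+2L$ and $g(s)=1/\max\{s,\epsilon\}$. Let $t\in(0,1)$ be a constant depending only on $k$, $\epsilon$ and $L$, to be fixed at the end. Take $2\theta$ to be the constant in Proposition \ref{detthe} for $k$, $\Lambda$ and $\delta=t^2$. Assume that $G$ satisfies the conclusion of that proposition. Assume also that it satisfies the conclusion of Lemma \ref{calculus}, with $\delta=t^2$, for both $g$ and $\log g$.

Put $W=H^{-1}=g(H)$ and $K=g(H_G)+tP$. We have $(d+1)^{-1}\leq g(H_G)\leq\epsilon^{-1}$. So $K\geq\Lambda^{-1}$ and $K_x\leq\Lambda$. Also, for large $n$,
$$
\|K\|_2\leq\epsilon^{-1}\sqrt{kn}+\theta n\leq2\theta n .
$$
Apply in turn Proposition \ref{detthe}, positivity of $P$, and Lemma \ref{calculus} together with \eqref{logdet}. This gives
\begin{equation}\label{lower}
\beta(K)+t^2n\geq\log\det K\geq\log\det g(H_G)\geq\beta(W)-kt^2n .
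\end{equation}

We now bound $\beta(K)$ from above. Positivity of $P$ gives $\|P_e\|\leq2L$. So the matrices $K_e$, $W_e+tP_e$ and $W_e$, and their analogues for vertices, all have spectrum in $[\Lambda^{-1},\Lambda]$. On the convex set of such matrices, the first two derivatives of $\log\det$ are bounded in terms of $k$ and $\Lambda$. Use Lemma \ref{calculus} to replace $K_e$ by $W_e+tP_e$ and $K_x$ by $W_x+tP_x$, and then expand in $t$. We obtain
\begin{align*}
\beta(K)&\leq\beta(W)+t\Big(\sum_e\tr\big((W_e)^{-1}P_e\big)-(d-1)\sum_x\tr\big((W_x)^{-1}P_x\big)\Big)+Ct^2n\\
&=\beta(W)+t\tr(H_GP)+Ct^2n .
\end{align*}
Here the equality is \eqref{local}, and $C$ depends only on $k$ and $\Lambda$. Comparison with \eqref{lower} gives $\tr(H_GP)\geq-(C+k+1)tn$. Any $t<\epsilon/(2(C+k+1))$ will therefore do.
\end{proof}

To apply this to a projection, we cut away the small set on which its diagonal is large.

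\begin{proposition}\label{negative}
For all $k\geq1$ and $\epsilon\in(0,1)$ there is $m$ such that the following holds with high probability. If $H$ is $\epsilon$-positive of size $k$, then there is no $m$-dimensional subspace of $\ell^2(V,\C^k)$ on which $\langle H_Gv,v\rangle\leq-\epsilon\|v\|^2$.
\end{proposition}

\begin{proof}
Take $\eta<1$ from Lemma \ref{sparse} with $\delta=\epsilon/4$. Let $r=\lceil8(d+1)/\epsilon\rceil$ and $L=N_r/\eta$. Take $\theta$ from Proposition \ref{flat}, and let $m=\lceil\theta^{-2}\rceil$. Assume that $G$ satisfies the conclusions of these two results.

Suppose that $Q$ is the orthogonal projection onto such a subspace, so that $\tr(H_GQ)\leq-\epsilon m$. The set $U_0=\{x~|~\tr Q_x>Lm/n\}$ has at most $n/L$ elements. Let $U_i$ be the set of vertices at distance exactly $i$ from $U_0$. As $\tr Q=m$, there is $i\in\{0,\dots,r-1\}$ with
$$
\tr(\chi_{U_i\cup U_{i+1}}Q)\leq\frac{2m}r .
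$$
Put $S=U_0\cup\dots\cup U_i$ and $\chi=1-\chi_S$. Then $|S|\leq N_rn/L=\eta n$, so Lemma \ref{sparsepos} gives
$$
\tr(\chi_SH_G\chi_SQ)\geq-\frac{\epsilon m}4 .
$$
The self-adjoint operator $O=\chi_SH_G\chi+\chi H_G\chi_S$ has norm at most $d+1$ and is supported on $U_i\cup U_{i+1}$. Hence $\tr(OQ)\geq-2(d+1)m/r\geq-\epsilon m/4$. It follows that $\tr(\chi H_G\chi Q)\leq-\epsilon m/2$.

The positive operator $P=\frac nm\chi Q\chi$ therefore satisfies
$$
\|P_x\|\leq L,\qquad\|P\|_2\leq\frac n{\sqrt m}\leq\theta n,\qquad\tr(H_GP)\leq-\frac{\epsilon n}2 .
$$
This contradicts Proposition \ref{flat}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{specthe}]
We may assume that $\epsilon\leq1$. The function $s\mapsto\epsilon/3-\operatorname{dist}(s,\spec A)$ is $1$-Lipschitz. So it is within $\epsilon/3$, on $[-N_R,N_R]$, of a real polynomial $h$ whose degree is at most a constant $D=D(R,\epsilon)$.

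The operator $h(A)$ is periodic, has propagation at most $DR$, and satisfies $0\leq h(A)\leq1$. On the span of the eigenvectors of $A_G$ whose eigenvalues are at distance at least $\epsilon$ from $\spec A$, we have
$$
h(A)_G=h(A_G)\leq-\epsilon/3 .
$$
Apply Lemma \ref{linear} to $h(A)$ with parameters $k$, $DR$ and $\epsilon/9$. The resulting $k'$ and $\epsilon'$ do not depend on $A$ or $G$. Proposition \ref{negative} for $k'$ and $\epsilon'$ now bounds the dimension of this span.
\end{proof}

For the application to ghosts we also need to know that the exceptional part is spread out. Write $p_G$ for the projection onto the constants in $\ell^2(V)$.

\begin{corollary}\label{structure}
For all $R\geq1$ and $\epsilon>0$ there are $m$ and $L$ such that the following holds with high probability. For every self-adjoint periodic operator $A$ of size one, propagation at most $R$ and norm at most one, there are functions $u_i,w_i:V\to\C$, bounded in modulus by $L$, such that
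$$
\Big\|A_G-\sum_{i=1}^mu_i\,p_G\,w_i\Big\|\leq3(\|A\|+\epsilon).
$$
\end{corollary}

\begin{proof}
Put $\rho=\|A\|+\epsilon$. We first claim that for some $\eta=\eta(R,\epsilon)>0$, with high probability, all such $A$ satisfy
\begin{equation}\label{small}
\|A_G\chi_S\|\leq\rho\quad\text{whenever }|S|\leq\eta n .
\end{equation}
Apply Lemma \ref{linear} to $\|A\|^2-A^2$ with parameters $1$, $2R$ and $\epsilon^2/3$. If a unit vector $v$ supported on $S$ has $\|A_Gv\|>\rho$, then $\langle H_GJ_Gv,J_Gv\rangle\leq-\epsilon'$. The vector $J_Gv$ is supported on at most $N_{2R}|S|$ vertices. For small enough $\eta$ this contradicts Lemmas \ref{sparsepos} and \ref{sparse} with $\delta=\epsilon'/2$. This proves the claim.

By Theorem \ref{specthe}, the part of $A_G$ with eigenvalues of modulus at least $\rho$ has rank at most $m$. Write it as $F=\sum_i\lambda_iv_iv_i^*$, with the $v_i$ orthonormal and $|\lambda_i|\leq N_R$. The set
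$$
S=\Big\{x~\Big|~\sum_i|v_i(x)|^2>\frac m{\eta n}\Big\}
$$
has at most $\eta n$ elements. With $\chi=1-\chi_S$, line \eqref{small} gives
$$
\|A_G-\chi F\chi\|\leq\|\chi_SA_G\|+\|\chi A_G\chi_S\|+\|A_G-F\|\leq3\rho .
$$
Finally, $\chi F\chi=\sum_i\lambda_if_i\,p_G\,\overline{f_i}$, where $f_i=\sqrt n\,\chi v_i$ is bounded by $\sqrt{m/\eta}$.
\end{proof}

\section{Main results}\label{mainsec}

We now return to a random sequence $(G_n)$ and its space $X$. Let $\Gpd_\infty(X)$ be the restriction of $\Gpd(X)$ to the boundary $\beta X\setminus X$ of the Stone--\v Cech compactification. We use the following result of Willett, which builds on work of Mendel and Naor \cite{MN}.

\begin{theorem}[{\cite[Theorem 1.5 and Lemma 5.3]{Willett}}]\label{willett}
Almost surely, $(G_n)$ is an expander and $\Gpd_\infty(X)$ has the Haagerup property.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{ghostthe}]
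We have $\sum1/a_n<\infty$. By the Borel--Cantelli lemma, almost surely, for each rational choice of the parameters, all but finitely many $G_n$ satisfy the conclusions of Lemma \ref{sparse} and Corollary \ref{structure}. Fix such a sequence, which we may assume is an expander.

Let $\mathcal J$ be the closed span in the statement. Expansion makes $p$ a continuous function of the graph Laplacian, so $p\in I(X)$ and $\mathcal J\subseteq I(X)$. Taking $u$ and $w$ to be supported at points shows that $\mathcal J$ contains every operator on a single block $\ell^2(V_n)$.

Conversely, let $a$ be a self-adjoint ghost, and let $\epsilon\in(0,1/4)$ be rational. Choose a self-adjoint operator $b=\bigoplus b_n$, of propagation at most an integer $R\geq1$, with $\|a-b\|\leq\epsilon$. As $a$ is a ghost and the degrees are bounded, for all large $n$
\begin{equation}\label{localsmall}
\|b_n\chi_U\|\leq2\epsilon\quad\text{whenever }U\subseteq V_n\text{ has diameter at most }21R .
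\end{equation}
We approximate $b_n$ for each large $n$.

First we remove the short cycles. Let $Z$ be the set of $7R$-singular vertices of $G_n$. It lies in the $7R$-neighbourhood of the cycles of length at most $14R$. Distinct such cycles are more than $16R$ apart. Otherwise some set of at most $44R$ vertices would contain more edges than vertices, contrary to Lemma \ref{sparse} with $\delta=1/(45R)$. So $Z$ is a union of sets of diameter at most $21R$ that are more than $2R$ apart. By \eqref{localsmall} and orthogonality, $\|b_n\chi_Z\|\leq2\epsilon$. The operator $c=(1-\chi_Z)b_n(1-\chi_Z)$ therefore satisfies $\|b_n-c\|\leq4\epsilon$.

Next we lift $c$ to the universal cover $T$ of $G_n$. Define a self-adjoint periodic operator by
$$
A_{xy}=\begin{cases}c_{\pi(x)\pi(y)}&\text{if }d(x,y)\leq R,\\0&\text{otherwise.}\end{cases}
$$
As $c$ vanishes on $Z$, we have $A_{G_n}=c$. Let $U=B(z;3R)$ be a ball in $T$ with $A\chi_U\neq0$. Then $U$ contains a lift of a vertex outside $Z$, so $\pi$ is injective on $B(z;4R)$. By path lifting, $\pi$ identifies $A\chi_U$ with $c\chi_{\pi(U)}$, which has norm at most $2\epsilon$ by \eqref{localsmall}. Lemma \ref{onl} gives $\|A\|\leq4\epsilon<1$.

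By Corollary \ref{structure}, $c$ is within $15\epsilon$ of a sum $\sum_{i=1}^mu_i\,p_{G_n}w_i$. Both $m$ and the bound on the functions are independent of $n$. So these sums, together with the finitely many remaining blocks of $a$, define an element of $\mathcal J$ within $20\epsilon$ of $a$. As $\epsilon$ was arbitrary, $I(X)=\mathcal J$.

In particular $p$ is a full projection in $I(X)$. The corner $pI(X)p$ is $\ell^\infty(\N)$, which gives the Morita equivalence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kthe}]
Write $I=I(X)$, $\Gpd=\Gpd(X)$ and $\Gpd_\infty=\Gpd_\infty(X)$. Let $\mathcal K_X\subseteq I$ be the ideal of compact operators in $C^*_u(X)$. By Theorem \ref{ghostthe}, the image of $p$ is full in $I/\mathcal K_X$, with corner $\ell^\infty(\N)/c_0(\N)$. Morita invariance of $K$-theory \cite{Exel} gives
$$
K_0(I/\mathcal K_X)=\ell^\infty(\N,\Z)\Big/\bigoplus_\N\Z,\qquad K_1(I/\mathcal K_X)=0 .
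$$
As $K_1(\mathcal K_X)=0$, it follows that $K_1(I)=0$ and that the sequence
\begin{equation}\label{ideal}
0\to K_0(\mathcal K_X)\to K_0(I)\to\ell^\infty(\N,\Z)\Big/\bigoplus_\N\Z\to0
\end{equation}
is exact.

We recall three standard facts, used in the same way in \cite{HLS,FSW} and \cite[Section 5]{Willett}.
\begin{enumerate}
\item The ideal $I$ is the kernel of the restriction map $C^*_u(X)\to C^*_r(\Gpd_\infty)$.
\item The decomposition of $\Gpd$ into $\Gpd|_X$ and $\Gpd_\infty$ gives a long exact sequence in $K^{top}_*$. It is compatible with assembly into the maximal algebras.
\item The groupoid $\Gpd|_X$ is proper, so assembly identifies $K_*^{top}(\Gpd|_X)$ with $K_*(\mathcal K_X)$.
\end{enumerate}
The extension of maximal algebras maps to the extension $0\to I\to C^*_u(X)\to C^*_r(\Gpd_\infty)\to0$. Hence assembly gives a map from the first of the following exact sequences to the second:
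{\small
\begin{gather*}
0\to K_1^{top}(\Gpd)\to K_1^{top}(\Gpd_\infty)\xrightarrow{\partial}K_0(\mathcal K_X)\to K_0^{top}(\Gpd)\to K_0^{top}(\Gpd_\infty)\to0,\\
0\to K_1(C^*_uX)\to K_1(C^*_r\Gpd_\infty)\xrightarrow{\partial}K_0(I)\to K_0(C^*_uX)\to K_0(C^*_r\Gpd_\infty)\to0 .
\end{gather*}}%
Tu's theorem says that assembly is an isomorphism for groupoids with the Haagerup property \cite{Tu}; see \cite{STY,Tu2} for the reduction to second countable groupoids. By Theorem \ref{willett}, the two maps on the terms involving $\Gpd_\infty$ are therefore isomorphisms.

By injectivity in \eqref{ideal}, these identifications give the two maps $\partial$ the same kernel and the same image $D$. Equality of the kernels proves part 1. In even degree, $\mu$ restricts to the inclusion $K_0(\mathcal K_X)/D\to K_0(I)/D$, and induces an isomorphism on the quotients by these subgroups. Part 2 follows from the snake lemma and \eqref{ideal}.
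\end{proof}

\begin{proof}[Proof of Corollary \ref{monster}]
Choose an expanding sequence $(G_n)$ that satisfies the conclusion of Theorem \ref{ghostthe}. By \cite[Corollaries 2.12 and 4.4]{Willett} we may also assume the following for all large $n$. There are integers $t_n\to\infty$, with $\diam(G_n)/t_n$ bounded, such that distinct cycles of length less than $t_n$ are at least $t_n$ apart.

Delete one edge from each such cycle. The resulting graph $G_n'$ is connected and has girth at least $t_n$. Rerouting a geodesic around the cycles shows that $\diam(G_n')\leq2\diam(G_n)+t_n$.

We check that $(G'_n)$ is an expander. Let $S\subseteq V_n$, and write $\partial S$ and $\partial'S$ for its edge boundaries in $G_n$ and $G_n'$. For each deleted edge in $\partial S$, take the ball in $G'_n$ of radius $\lfloor t_n/3\rfloor$ about its endpoint in $S$. These balls are disjoint, and each has at least $t_n/3$ vertices. Each is either contained in $S$ or contains an edge of $\partial'S$. So $|\partial S|\leq2|\partial'S|+3|S|/t_n$, and expansion follows.

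Osajda \cite{Osajda} proved that any sequence of finite connected graphs with bounded degree, girth tending to infinity, and bounded ratio of diameter to girth has a subsequence whose members embed isometrically in the Cayley graph of one finitely generated group $\Gamma$. Apply this to $(G'_n)$. Translate the copies so that their mutual distances tend to infinity, and let $Y\subseteq\Gamma$ be their union. Let $\mathcal A$ be the closure of the bounded functions on $\Gamma$ supported within finite distance of $Y$, with the right translation action. The associated transformation groupoid is Morita equivalent to $\Gpd(Y)$, so its assembly map identifies with \eqref{assmap} for $Y$; see \cite{STY} and \cite[Section 8]{WY}.

Modulo compact operators, an element of $C^*_u(Y)$ is block diagonal, and its block diagonal part belongs to $C^*_u(X)$. The Kazhdan projection of $Y$ belongs to $C^*_u(Y)$ by expansion. The formula in Theorem \ref{ghostthe} thus shows that this projection generates the ghost ideal of $Y$ modulo compact operators. The boundary groupoid of $Y$ has the Haagerup property because the girths tend to infinity \cite{FSW}. These are the only two facts about the space used in the proof of Theorem \ref{kthe}, so that proof applies to $Y$.
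\end{proof}

We end with two remarks on the scope of the results.

\begin{remark}
Expansion and large girth together do not imply the conclusion of Theorem \ref{ghostthe}. Suppose that an expander with girth tending to infinity contains $d'$-regular subgraphs, with $d'\geq3$, on vertex sets $S_n$ of size $o(|V_n|)$. Take a continuous function that vanishes on $[-2\sqrt{d'-1},2\sqrt{d'-1}]$ and equals one at $d'$, and apply it to the adjacency operator of these subgraphs. The result is a ghost $a$ with $\|a\chi_{S_n}\|\geq1$. On the other hand, $\|upw\chi_{S_n}\|\to0$ for all $u,w\in\ell^\infty(X)$. Small regular subgraphs occur even in number theoretic Ramanujan graphs \cite{KK}.
\end{remark}

\begin{remark}\label{roerem}
An element of the Roe algebra $C^*(X)$ may use matrix weights of arbitrarily large size on $G_n$. Lemma \ref{sparsepos} is independent of this size, but the set $\mathcal N$ in the proof of Proposition \ref{detthe} grows with it. By Theorem \ref{kthe} and naturality of assembly in the coefficients, every class in $K_*(C^*(X))$ that comes from $C^*_u(X)$ is an index plus an integer combination of subprojections of $p$. We do not know whether the full cokernel of the coarse assembly map of a random sequence is $\prod_\N\Z/\bigoplus_\N\Z$. A first test is whether $m$ in Theorem \ref{specthe} can be taken linear in $k$, for all $k$ simultaneously.
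\end{remark}

\end{document}
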